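# A polynomial rate and exponential concentration in the Archimedean limit of random sorting networks

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *sorting network* is a sequence of $N=\binom n2$ adjacent swaps that reverses $n$ wires. Choose one uniformly at random. Let $\sigma(a,k)$ be the position of wire $a$ after $k$ swaps, and put
$$y_a(s)=\frac{2\sigma(a,\lfloor Ns\rfloor)-n-1}{n-1},\qquad 0\le s\le1 .$$
The vector $y(s)$ moves on a sphere centred at $0$ in the hyperplane $\sum_a y_a=0$. Its distance from a great circle is
$$\mathsf d_n=\inf_w\ \sup_{0\le s\le 1}\ \|y(s)-y(0)\cos\pi s-w\sin\pi s\|_\infty ,$$
where $w$ ranges over the points of the sphere orthogonal to $y(0)$. Every trajectory $y_a$ is within $2\mathsf d_n$ of a sine curve of amplitude at most one.

**Previous results.** Angel, Holroyd, Romik and Virág [AHRV] conjectured that $\mathsf d_n\to0$ in probability. Their simulations suggest $\mathsf d_n\approx n^{-1/2}$. Dauvergne [D] proved the conjecture, building on [ADHV, GR, DV]. His theorem gives no rate for the distance or for the exceptional probability. To my knowledge it is still the best result, and the recent survey [BFW] records it in this qualitative form. Large deviation bounds are known for a different model, the relaxed sorting networks of [KV].

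**New results.**

**Theorem 1.** *There is an absolute constant $C$ such that for all $n\ge3$ and $0<\varepsilon\le\frac12$,*
$$\mathbb P(\mathsf d_n>\varepsilon)\le C\exp(-\varepsilon^{C}n).$$
*In particular $\mathbb P(\mathsf d_n>n^{-\gamma})\le Ce^{-\sqrt n}$ for an absolute $\gamma>0$.*

*The speed $n$ is optimal: for each $\varepsilon\le1/36$ and all large $n$, $\mathbb P(\mathsf d_n>\varepsilon)\ge\exp(-6\sqrt\varepsilon\,n)$.*

Thus all wires stay within $n^{1-\gamma}$ positions of sine curves. The exponent obtained is small, and the predicted value $1/2$ remains open.

The main step concerns the local limit of the network. Let $Z(t)$ be the displacement of a wire in this limit. Dauvergne and Virág [DV] proved that $S=\lim Z(t)/t$ exists. We give a rate.

**Theorem 2.** *There are $C,\gamma>0$ such that $\mathbb E|Z(t)-tS|\le Ct^{1-\gamma}$ for all $t>0$.*

**Method.** Section 3 approximates short time slabs of the network by independent blocks, using the monotone tableau dynamics of [ADHV]. This controls correlations in space but not in time. The new ingredient is an exact integration-by-parts identity for the local limit (Proposition 9), obtained by moving one crossing to another place where the same two wires are adjacent. It turns concentration of swap counts into equidistribution of speeds, which yields Theorem 2. Theorem 1 then follows from stability in Wirtinger's inequality. The qualitative results of [D] are used as inputs.

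Throughout, $C$ and $\gamma$ are positive absolute constants that may change from line to line.

## 2. Setting and quoted results

Put $T=N/n=(n-1)/2$. Perform the swaps at the order statistics of $N$ independent uniform times in $[0,T]$. This gives a random set $X$ of points $(t,i)$, where *edge* $i$ joins positions $i$ and $i+1$. Position $n$ is the *top*. Until the end of Section 6, $y_a(s)$ denotes the rescaled position at time $sT$.

Extend $X$ to all times by the symmetry $(t,i)\mapsto(t+T,n-i)$, so that $y_a(s+1)=-y_a(s)$. Its law is invariant under time shifts, time reversal and spatial reflection [AHRV].

**(A) Counting.** Let $f^\nu$ be the number of standard tableaux of shape $\nu$. Then $\rho(\nu)=f^\nu/|\nu|!$ is the volume of the set of monotone fillings of $\nu$ by numbers in $[0,1]$. It is the reciprocal of the product of the hook lengths. If the rows are $\nu_0\le\dots\le\nu_{n-1}$ and $l_j=\nu_j+j$, then
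$$\rho(\nu)=\prod_{i<j}(l_j-l_i)\Big/\prod_j l_j!.$$
A permutation whose Lehmer code is a partition $\nu$ has $f^\nu$ reduced words [St].

**(B) The Edelman–Greene bijection** [EG; see ADHV, §2]. Identify the cells of the staircase $\triangle$ with the integer intervals $[i,j]\subset[1,n-1]$. Row $j$ consists of those with right endpoint $j$. Label the cells uniformly at random by numbers in $[0,T]$, increasing with inclusion.

Remove the smallest label $t$, which lies in some cell $[i,i]$, and output $(t,i)$. Fill the hole by the smaller label among the cells covering it, fill the new hole in the same way, and so on. Repeating this produces $X$. The procedure makes sense on any set of cells closed under taking subintervals, and we call its output the *word* of the tableau.

The net displacement of any wire during $[t,T]$ is at most the length of the longest row or column of the shape initially occupied by the labels exceeding $t$ [AHRV, Lemma 18].

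**(C) The local limit** [ADHV, GR]. Put $\lambda(y)=\sqrt{1-y^2}$ and $\lambda_x=\lambda(2x/n-1)$. There is a swap process $U$ on $\mathbb R\times\mathbb Z$, stationary in time and space and ergodic in space, with the following property. If $2x/n-1\to y\in(-1,1)$, then $X$ recentred at position $x$ converges in law to $U^{\lambda(y)}$, where $U^\lambda$ is $U$ run at speed $\lambda$. Convergence is Skorokhod convergence of each wire. Two wires of $U$ cross at most once.

**(D) Speeds** [DV, D]. The process $U$ seen from a tagged wire is stationary in time. The number $Q(t)$ of swaps of that wire has mean $8t/\pi$. Hence the wire has a speed $S$, the same as $t\to\pm\infty$, and $\mathbb E[Z(t)\mid S]=tS$. The law $\mu$ of $S$ is the arcsine law on $[-\pi,\pi]$. Its density is at least $\pi^{-2}$, and
$$\mathbb ES^2=\pi^2/2,\qquad \iint|v-w|\,d\mu(v)\,d\mu(w)=8/\pi .$$
Finally, $\mathsf d_n\to0$ in probability.

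## 3. Approximation by independent blocks

Let $k_j(t)$ count the labels at most $t$ in row $j$ of the initial tableau. Thus $k_0=0$ and $k_j\le k_{j-1}+1$. Put $l_j=2j-k_j$ and $|k|=\sum k_j$. By (A), $k$ is a Markov chain in which $k_j$ increases at rate $r_j(k)/(T-t)$, where
$$r_j(k)=l_j\prod_{0\le i<n,\ i\ne j}\Big(1-\frac1{l_j-l_i}\Big),\qquad \sum_j r_j(k)=N-|k|. \tag{1}$$
With $\alpha_j=4^{-j}\binom{2j}{j}$, we have $r_j(0)=4j(n-j)\alpha_j\alpha_{n-j}\le n$. Inspecting the factors gives the monotonicity
$$k\le k',\quad k_j=k_j'\quad\Longrightarrow\quad r_j(k)\le r_j(k'). \tag{2}$$

**Lemma 3.** *If $k$ is supported in an interval $I$, then $\sum_{j\in I} r_j(k)\le\sum_{j\in I} r_j(0)$. If also $K\ge\max(2,\max_jk_j,\log|I|)$, then*
$$r_j(k)\le CK^2n\ \text{ for all }j,\qquad \sum_{j\in I} r_j(k)\ge\sum_{j\in I} r_j(0)-CK^3n .$$

*Proof.* The first claim follows from (1) and from (2) applied outside $I$.

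A factor in (1) with $|i-j|>2K$ is at most $1+K/(i-j)^2$ times its value at $k=0$. The other factors have product at most $2K+1$, and at $k=0$ their product is at least $1/(C\sqrt K)$. This proves the bound on $r_j(k)$.

If $j$ is farther than $2K$ from $I$, the same comparison gives $r_j(k)-r_j(0)\le CnK\sum_{i\in I}(i-j)^{-2}$. So the rates outside $I$ increase by at most $CK^3n$ in total. Now use (1) and $|k|\le Kn$. ∎

**Lemma 4.** *For integers $K\geq 1$ and $L\le T$, $\mathbb P(k_j(L)\ge K)\le(CL/K)^{K(K+1)/2}$.*

*Proof.* On this event every label in the set $A$ of subintervals of $[j-K+1,j]$ is at most $L$. Dropping the inequalities between $A$ and its complement bounds the probability by $(L/T)^{|A|}\rho(A)\rho(\triangle\setminus A)/\rho(\triangle)$.

A cell of length $e$ has hook length $2e-1$. Deleting $A$ shortens by $d$ the hooks that continue its row or column of length $d$. The ratio of the $\rho$'s is therefore at most
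$$\prod_{d=1}^K\prod_{e=d+1}^n\Big(\frac{2e-1}{2e-1-d}\Big)^2\le\prod_{d=1}^K(Cn/d)^d\le(Cn/K)^{|A|}.\qquad∎$$

Fix a time horizon $1\le L\le T/4$ and an integer $K\ge C_0L$. We take $C_0$ large enough that what follows also holds with horizon $2L$.

Give each row an independent unit Poisson process of points $(t,h)$, $h>0$, and let it jump when $h\le r_j(k)/(T-t)$. For an interval $I$, define $k^I$ from the same points, but allow jumps only in rows $j\in I$ with $k^I_j<K$. By (2), $k^I$ increases with $I$, and $k^I\le k$. Disjoint intervals give independent processes. The word of $k^I$ uses only edges in $I$.

Call $I$ a *block* if $|I|\le e^{K/10}$. All jump rates in a block are at most $\Lambda=CK^2$. A *chain* is a sequence of jumps at increasing times whose successive rows differ by at most $K$. Call a block *exceptional* if, by time $L$, some row of $k^I$ reaches $K$ or there is a chain of length $K^5$. The expected number of chains of length $p$ from a given row is at most $((2K+1)\Lambda L)^p/p!$. With Lemma 4 this gives
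$$\mathbb P(I\text{ is exceptional})\le2|I|e^{-K}. \tag{3}$$

**Lemma 5.** *Partition an interval $I$ into blocks $I_1,\dots,I_q$. Let $\bar k=k^I$; when $I=[1,n-1]$ we also allow $\bar k=k$. Let $\mathcal N$ count the edges on which the word of $\bar k$ differs, during $[0,L]$, from the union of the words of the $k^{I_p}$. Put*
$$Y=\sum_p\big(1+|I_p|\mathbf 1\{I_p\text{ exceptional}\}\big).$$
*Then $\mathbb P(\mathcal N>K^C(Y+x))\le e^{-x}$ for $x\ge0$.*

*Proof.* Put $\underline k=\sum_p k^{I_p}\le\bar k$ and $D_t=|\bar k(t)|-|\underline k(t)|$. Let $J_t$ count the jumps made by $\bar k$ alone, and let $u$ be their rate. Jumps made by $\underline k$ alone occur only in rows where the two processes differ, so their rate $d$ is at most $\Lambda D_t$. By Lemma 3,
$$u-d\le b_t:=CK^3\big(q+\#\{j:\underline k_j(t)=K\}\big)\le CK^3Y .$$
Take $\theta=\frac12(1+2\Lambda L)^{-2}$ and $\beta_t=2\theta\Lambda(L-t)$. Then $e^{\theta+\beta_t}\le2$ and $e^{\theta+\beta_t}+e^{-\beta_t}-2\le2\theta$. Consequently
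$$u(e^{\theta+\beta_t}-1)+d(e^{-\beta_t}-1)+\beta_t'D_t\le b_t ,$$
so $\exp(\theta J_t+\beta_tD_t-\int_0^tb)$ is a supermartingale. Hence $J_L\le K^C(Y+x)$ outside an event of probability $e^{-x}$. At most $J_L$ rows ever differ.

We now pass from tableaux to words. In a slide, a label moves to a maximal proper subinterval of its cell exactly when no smaller label occupies that subinterval after the slide. So its motion is determined by its initial cell and by the motions of the smaller labels whose initial cells meet its own.

Consider an edge $i$ in a non-exceptional block, farther than $3K^6$ from the ends of the block and from every row that ever differs. In both tableaux, any cell with label at most $L$ that comes within $2K^6$ of $i$ has length less than $K$, since these cells are closed under taking subintervals. A label exiting at $i$ starts in a cell containing $i$. Its successive dependencies form a chain, so they remain within $2K^6$ of $i$, where the tableaux agree. Thus the words agree at $i$, and $\mathcal N\le CK^6(Y+J_L)$. ∎

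**Universal blocks.** Let $I=(x,x+M]$ with $\sqrt n\le x\le n-\sqrt n$ and $\sqrt n\ge C(M+K)$. Compare $r_j(k^I)$, $j\in I$, with $r_x(0)$ factor by factor. For $|i-x|>2M$ the ratio of the factors is $1+O(M/(i-x)^2)$. Hence the rates of $k^I$ are
$$\lambda_x\,\hat r\cdot\big(1+O((M+L)/\sqrt n)\big),$$
where $\hat r\le CK^2$ depends only on the recentred row and configuration. Call the chain with rates $\lambda\hat r$ the *universal block of speed $\lambda$*. Using the same Poisson points, it agrees with $k^I$ on $[0,L]$ except with probability $(MK)^C(n^{-1/2}+|\lambda-\lambda_x|)$.

We also have a coupling with the local limit.

> **(∗)** On $[0,L]\times(0,qM]$, the process $U$ can be coupled with the words of $q$ independent universal blocks of length $M$ and speed $1$, so that the expected number of differing edges is at most $K^Cq$.

To see this, cut all rows into blocks of length $M$, the last possibly shorter. Lemma 5 with horizon $2L$ and (3) give $\mathbb E\mathcal N\le K^Cn/M$. So some $q$ consecutive blocks in the middle half contain at most $K^Cq$ differing edges in expectation. Take a subsequential weak limit as $n\to\infty$, use (C), and rescale time. Agreement at an edge is preserved in the limit.

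For $L\ge2$, an *$L$-statistic* is a measurable function $\Xi$, with $|\Xi|\le1$, of the swaps in $[0,L]\times[-L,L]$. Write $\Xi_x$ for its spatial translate by $x$.

**Proposition 6.**

(a) *Fix $L$. For large $n$ and any $L$-statistics $\Xi^{(x)}$,*
$$\operatorname{Var}\sum_{x=1}^{n-1}\Xi^{(x)}_x(X)\le n(\log n)^C.$$

(b) *For every $L$-statistic and $R\geq 1$,*
$$\mathbb E\Big|\frac1R\sum_{x=1}^R\Xi_x(U)-\mathbb E\,\Xi(U)\Big|\le L^CR^{-1/4}.$$

(c) *In $U$, the numbers of swaps of a given wire and at a given edge during $[0,1]$ have finite second moments.*

(d) *For every $L$-statistic and $0<\eta\le\frac12$,*
$$\mathbb P\Big(\Big|\frac1n\sum_{x=1}^n\Xi_x(X)-\frac12\int_{-1}^1\mathbb E\,\Xi(U^{\lambda(y)})\,dy\Big|>\eta\Big)\le Ce^{-(\eta/L)^Cn}.$$

*Proof.* (a) Take $K=\lceil\log^2n\rceil$, so that every interval is a block. Let $\Sigma_I$ be the sum over $x\in I$, evaluated on the word of $k^I$. If $I$ is bisected into $I_1,I_2$, then Lemma 5 and (3) give $\|\Sigma_I-\Sigma_{I_1}-\Sigma_{I_2}\|_2\le K^C$. By independence,
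$$\operatorname{sd}\Sigma_I\le(\operatorname{Var}\Sigma_{I_1}+\operatorname{Var}\Sigma_{I_2})^{1/2}+K^C .$$
Iterating gives $\operatorname{sd}\Sigma_{[1,n-1]}\le K^C\sqrt n\log n$. Lemma 5 with $q=1$ compares this sum with the one for $X$.

(b) Use (∗) with $M=\lceil\sqrt R\rceil$ and $K=\lceil C_0L+10\log M\rceil$. Discard the terms within $L+1$ of a block end. Up to an $L^1$ error $K^C/M$, the average becomes a sum of $O(\sqrt R)$ independent terms, each of size $O(R^{-1/2})$.

(c) In a non-exceptional block, the successive swaps of one wire, or at one edge, come from a chain. So there are fewer than $K^5$ of them. Apply (∗) and (3) with $M=\lfloor e^{K/10}\rfloor$, and average over positions. Each count in $U$ is at least $K^5$ with probability at most $K^Ce^{-K/10}$.

(d) Take $M=\lceil(L/\eta)^{C_1}\rceil$ and $K=\lceil C_0L+10\log M\rceil$, with $C_1$ so large that each error $K^C/M$ below is at most $\eta/10$. We may assume that $n$ exceeds any fixed power of $M$, since otherwise the claim is trivial.

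Cut the rows into $q\asymp n/M$ blocks. Hoeffding's inequality for $Y$ and Lemma 5 give $\mathcal N\le K^Cq$ outside probability $2e^{-q/M^2}$. Up to an error $K^C/M$, our average is then an average of independent bounded block contributions. That average is within $\eta/10$ of its mean outside probability $2e^{-\eta^2q/C}$.

Replacing the blocks by universal blocks, and the sum over blocks by an integral, changes the mean by at most $M^C/\sqrt n$. By (∗), the mean contribution of a universal block of speed $\lambda\le1$ is within $K^C/M$ of $\mathbb E\,\Xi(U^\lambda)$. ∎

## 4. Moving a crossing

### 4.1 The finite network

At a point $z=(u,i)\in[0,T]\times[1,n-1]$ there are two adjacent wires, a *lower* and an *upper* one. Let $z^*\in X$ be their crossing. The *span* of $z$ is the time interval between $z$ and $z^*$. Put
$$X^z=(X\cup\{z\})\setminus\{z^*\}.$$
This exchanges the paths of the two wires on the span and changes nothing else, so $X^z$ is again a network. The same move underlies Little's bijection [Li].

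Let $\mathbb M=\mathbb P\otimes dz$, where $dz$ is Lebesgue measure in time and counting measure in space. The map $(X,z)\mapsto(X^z,z^*)$ is an involution. It preserves $\mathbb M$, because it only exchanges the roles of two among $N+1$ points.

Given numbers $c_a$ attached to the wires and a function $\Xi$, put
$$\nabla c(z)=c_{\rm lower}-c_{\rm upper},\qquad \Delta\Xi=\Xi(X^z)-\Xi(X).$$
Both change sign under the involution. The sum of $\nabla c$ over edges telescopes, so
$$B:=\int\nabla c\,dz=\int_0^T(c_{\rm bottom}-c_{\rm top})\,du,\qquad \mathbb E[B\,\Xi]=-\tfrac12\mathbb M[\nabla c\,\Delta\Xi]. \tag{4}$$
In particular $\mathbb EB=0$.

**Lemma 7.** *If $|c_a-c_b|\le|a-b|/n$ for all $a,b$, then $\mathbb EB^2\le Cn^{7/8}$.*

*Proof.* In this proof rescale time to $[0,1]$. Let $\tau_a$ be the time wire $a$ spends on top. For $a<b$, let $\Pi_{ab}$ be the $\mathbb M\otimes ds$ measure of the triples $(X,z,s)$ such that:

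- the wires at $z$ are $a$ and $b$, and $z$ precedes $z^*$;
- $s$ lies in the span, and the upper wire is on top at time $s$.

By the involution, the value is the same if instead $z$ follows $z^*$.

Now $\Delta B$ equals $-\nabla c$ multiplied by the time, within the span, that the upper wire spends on top plus the time the lower wire spends at the bottom. Take $\Xi=B$ in (4) and use reflection symmetry. After restoring the time scale, it suffices to prove
$$\sum_{a<b}(b-a)^2\Pi_{ab}\le Cn^{7/8}. \tag{5}$$

*Step 1: a conservation law.* Suppose wire $a>1$ is on top at time $s$. It has crossed every $b>a$ and no $b<a$, and it has not been at the bottom. Up to time $s$, the time for which it has a lower neighbour minus the time for which it has an upper neighbour is thus its time on top.

Contacts with wires $b>a$ cancel in expectation in this difference, since the involution preserves the configuration at time $s$. Integrating over $s$ gives $\sum_{b<a}\Pi_{ba}=\frac12\mathbb E\tau_a^2$ for $a>1$. The same argument after time $s$ gives $\sum_{b>a}\Pi_{ab}=\frac12\mathbb E\tau_a^2$ for $a<n$. Subtracting and summing over $a\le j$,
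$$\sum_{a\le j<b}\Pi_{ab}=\tfrac12\mathbb E\tau_1^2\qquad(1\le j<n).$$

By (2), the first swap at edge $n-1$ arrives at rate at least $r_{n-1}(0)\ge\sqrt n/C$. Time reversal gives $\mathbb E\tau_1^2\le C/n$, and hence
$$\sum_{a<b}(b-a)\Pi_{ab}\le C. \tag{6}$$
By stationarity we also have $\max_a\tau_a\le n^{-1/2}\log^2n$ outside probability $Cn^{-10}$.

*Step 2: concentration of the top wire.* This is a moment computation in the spirit of those for Schensted insertion in [MS]. Let $A=\{a_1>\dots>a_m\}$, and choose for each $j$ a time when $a_j$ is on top. These times increase with $j$. Add a wire $a_0=n+1$, and insert a swap at edge $n$ at each chosen time.

In the final permutation, position $n+1-a_j$ holds $a_{j-1}$, position $n+1$ holds $a_m$, and the other positions are unchanged. Its Lehmer code at position $n+1-a$ is $a-1+\mathbf 1_{a\in A}$. This is a partition $\nu$ of $N+m$, so the new word is reduced. The construction is injective and preserves volume. By (A),
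$$\mathbb E\prod_{a\in A}\tau_a\le\frac{\rho(\nu)}{\rho(\triangle)}=\prod_{a\in A}p_a\prod_{\substack{a<b\\ a,b\in A}}\Big(1+\frac1{4(b-a)^2-1}\Big),\qquad p_a=\alpha_{a-1}\alpha_{n-a}.$$
Here $\sum p_a=1$ and $1/(Cn)\le p_a\le C/\sqrt n$.

For an interval $I$, write $\tau(I)$ and $p(I)$ for the sums over $I$. Summing over ordered $m$-tuples of distinct elements of $I$, one element at a time, gives
$$\mathbb E\big(\tau(I)-m\max_a\tau_a\big)_+^m\le\big(p(I)+Cm/\sqrt n\big)^m .$$
Take $m=\lfloor n^{1/4}\rfloor$. By Markov's inequality, outside probability $Cn^{-10}$ we have $\tau(I)\le p(I)+n^{-1/8}$ for all $I$. Call such a network *typical*.

In a triple counted by $\Pi_{ab}$, the top wire at time $s$ is $b$ in $X$ and $a$ in $X^z$. So $s\le\tau([b,n])$ in $X$, and $1-s\le\tau([1,a])$ in $X^z$. If both networks are typical, this forces $b-a\le Cn^{7/8}$. The remaining triples have total measure at most $Cn^{-9}$. Together with (6), this proves (5). ∎

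### 4.2 The local limit

We use the same notation for $U$, with $\mathbb M$ restricted to those $z$ whose two wires cross. The involution still preserves $\mathbb M$: pass to the limit in (C), near time $T/2$, with continuous test functions compactly supported in $(z,z^*)$. The move does not change the speeds of the wires.

Let $S_x$ be the speed of the wire at position $x$ at time $0$. Let $d_z(t)$ be the distance at time $t$ between the two wires at $z$. For a tagged wire, let $\mathcal M_t$ be the set of $(U,z)$ for which it is one of these two wires and the span contains $t$.

**Lemma 8.** *Two wires of $U$ cross if and only if their speeds differ, and the faster one moves up. Moreover $\mathbb M[|\nabla S|;\mathcal M_0]\le4$.*

*Proof.* Wires with different speeds cross in this way, since their orders as $t\to\pm\infty$ are opposite.

For the converse, fix an interval $A$ of speeds. The net upward flux of wires with speed in $A$ through an edge during $[0,t]$ has mean $\mathbb E[Z(t);S\in A]=t\int_Av\,d\mu$. Divided by $t$, it converges by the ergodic theorem. Fluxes through neighbouring edges differ by at most one, so the limit is constant by spatial ergodicity.

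Applying the spatial ergodic theorem at time $t$, the net flux across a tagged wire is $t\int_A(v-S)\,d\mu(v)+o(t)$ in probability. Use half-lines $A$ with rational endpoints on either side of $S$, and Fatou's lemma. The tagged wire crosses wires of different speed at mean rate at least $\iint|v-w|\,d\mu\,d\mu=8/\pi$. This is its total mean swap rate, so there are no other crossings.

For the bound, let $c_a$ be minus the position of wire $a$ at time $0$. By spatial stationarity, $\mathbb E\nabla c(z)=1$ at every $z$. Integrate over $z\in[0,t]\times\{0\}$. Pairs that cross during $[0,t]$ contribute zero, by the involution and spatial stationarity. All other pairs have $\nabla c=d_z(0)>0$. Keep only those that cross after time $t$, and translate $z$ to the origin $o$. Writing $t^*$ for the time of $o^*$, we get
$$1\ge\int_0^t\mathbb E\big[t^{-1}d_o(w-t);\ w<t^*<\infty\big]\,dw .$$
Fatou's lemma gives $\mathbb E[|\nabla S(o)|(t^*)_+]\le1$. The involution gives the same bound for the negative part. By stationarity, $\mathbb M[|\nabla S|;\mathcal M_0]=2\mathbb E[|\nabla S(o)||t^*|]\le 4$. ∎

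**Proposition 9.** *Attach to each wire of $U$ the value $c(S)$, where $c$ is Lipschitz. Let $\Theta$ be a bounded measurable function of the swaps in a bounded rectangle $W$, and let $\psi$ be bounded and Lipschitz. For $\Xi=\Theta\,\psi(S_{x_1},\dots,S_{x_r})$,*
$$\mathbb M[\nabla c\,\Delta\Xi]=0,$$
*and the integral converges absolutely.*

*Proof. Step 1: the initial position determines the local speed.* Choose a uniform wire of $X$, with trajectory $y$. Put $D=-\pi y(0)=\pi y(1)$. Let $V_R$ be its displacement during $[T/2,T/2+R]$, divided by $R$. With $h=R/T$, stationarity gives
$$\mathbb E[V_RD]=\pi\,\mathbb E\int_0^1\frac{y(s+h)-y(s)}h\;y(s+\tfrac12)\,ds .$$
The total variation of $y$ over a unit interval is $2$. So by (D) we may replace $y(s+\frac12)$ by its approximating sine curve, at cost $o(1)$. Moving the difference quotient onto that curve shows that $\mathbb E[V_RD]\to\pi^2/3$.

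Take any subsequential joint limit of $D$, $y(1/2)$ and the network seen from this wire at time $T/2$. The last is $U^\lambda$ with $\lambda=\lambda(y(1/2))$. The variables $V_R$ are uniformly integrable, because the swap count that dominates $R|V_R|$ has mean $2R$ both before and after the limit. Letting $R\to\infty$ gives $\mathbb E[\lambda SD]=\pi^2/3$. Also $\mathbb E(\lambda S)^2=\mathbb ED^2=\pi^2/3$. Hence $D=\lambda S$. Shifting the uniform position, the same holds simultaneously for any finite set of nearby wires.

*Step 2: the case $\psi=1$.* The claim asserts that a finite signed measure on configurations in $W$ vanishes, so we may assume that $\Theta$ is continuous. In both $X$ and $U$, the involution gives
$$\mathbb M[\nabla c\,\Delta\Theta]=\mathbb E\int_W\nabla c\,\Delta\Theta\,\big(1+\mathbf 1\{z^*\notin W\}\big)\,dz. \tag{7}$$

Fix $0<\eta<\frac12$ and put $c_a=c(-\pi y_a(0))$. Evaluate $\Theta$ on $X$ recentred at $(T/2,x)$, with time multiplied by $\lambda_x$. Let $\Theta_n$ be the average of these values over $|2x/n-1|\le\eta$. By Lemma 7 and Proposition 6(a),
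$$|\mathbb E[B\,\Theta_n]|=O\big(n^{7/16}\,n^{-1/2}(\log n)^C\big)\longrightarrow0 .$$

Insert this in (4), and pass to the limit in (7) using Step 1 and bounded convergence. Pairs that do not cross in the limit have equal speeds and contribute zero. With $c_\lambda(v)=c(\lambda v)$, we obtain
$$\int_{-\eta}^{\eta}\lambda(y)^{-1}\,\mathbb M[\nabla c_{\lambda(y)}\,\Delta\Theta]\,dy=0 .$$
Divide by $\eta$ and let $\eta\to0$.

*Step 3: general $\psi$.* Tag the wires at $x_1,\dots,x_r$. Let $\psi_R$ be $\psi$ evaluated at their average velocities over $[0,R]$. Note that $|\nabla c|\,|\Delta\Theta|$ is $\mathbb M$-integrable.

Only moves that involve a tagged wire and whose span meets $[0,R]$ can alter these trajectories on $[0,R]$. Such moves have finite $|\nabla c|\,\mathbb M$-mass: either $z$ or $z^*$ has its time in $[0,R]$, or Lemma 8 applies. Step 2 applies to $\Theta\psi_R$ multiplied by the indicator that the tagged wires stay in $[-R',R']$ during $[0,R]$. Dominated convergence as $R'\to\infty$ proves the identity for $\Theta\psi_R$.

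Finally, $e_R=\psi_R-\psi$ tends boundedly to $0$, and $\Delta(\Theta e_R)=e_R\Delta\Theta+\Theta(U^z)\Delta e_R$. Dominated convergence handles the first term. By Lemma 8, it also handles the second term on the sets $\mathcal M_0$ of the tagged wires. Elsewhere $\Delta e_R$ vanishes outside their sets $\mathcal M_R$, where it is $O(\min(1,d_z(R)/R))$. By stationarity along a tagged wire,
$$\mathbb M\big[|\nabla S|\min(1,d_z(R)/R);\mathcal M_R\big]=\mathbb M\big[|\nabla S|\min(1,d_z(0)/R);\mathcal M_0\big]\to0.\qquad∎$$

## 5. Equidistribution of speeds and proof of Theorem 2

The *lens* of $z$ is the set of points $(t,i)$ such that $t$ is in the span and edge $i$ lies between the two wires at time $t$.

**Lemma 10.** *For every point $z_0$, $\ \mathbb M[(\nabla S)^2;\ z_0\in\operatorname{lens}(z)]\le C$.*

*Proof.* When $\Theta=1$, Proposition 9 extends to bounded Borel $\psi$, since by Lemma 8 it asserts that a finite signed measure vanishes. Apply it with $c(S)=S$ and
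$$\psi=\sum_{j\ge1}\kappa(j)\mathbf 1\{S_0>S_j\},\qquad \kappa(j)=(1-j/R)_+.$$
Let $\mathbb M_0$ be $|\nabla S|\,\mathbb M$ restricted to moves whose span contains time $0$ and whose lower wire is then at position $0$. Its mass is at most $4$. By spatial stationarity, the identity reads
$$\mathbb M_0[\operatorname{sgn}(\nabla S)\,\Delta\mathcal H]=0,\qquad \mathcal H=\sum_{i<j}\kappa(j-i)\mathbf 1\{S_i>S_j\}.$$
The sum $\mathcal H$ is formal, but $\Delta\mathcal H$ is a finite sum.

Such a move exchanges $S_0$ and $S_d$, where $d=d_z(0)$. A wire between these positions must enter and leave the lens, so it crosses both wires in the same direction. By Lemma 8, its speed is strictly above both or strictly below both, and it contributes nothing to $\Delta\mathcal H$. Therefore
$$\operatorname{sgn}(\nabla S)\,\Delta\mathcal H\ge-1+\sum_{j\ge1}\big(\kappa(j)-\kappa(j+d)\big)\big(\mathbf 1\{S_{-j}\in A\}+\mathbf 1\{S_{d+j}\in A\}\big),$$
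where $A$ is the open interval between $S_0$ and $S_d$.

The sum is nonnegative. By the ergodic theorem it tends to $2d\mu(A)\ge2d|\nabla S|/\pi^2$ as $R\to\infty$. Fatou's lemma gives $\mathbb M_0[d\,|\nabla S|]\le C$. By stationarity, this is the claim. ∎

**Proposition 11.** *For every interval $A$ and integer $L\ge1$,*
$$\mathbb E\big|\#\{1\le x\le L:S_x\in A\}-L\mu(A)\big|\le CL^{1-\gamma}.$$

*Proof.* Let $c$ be $1$-Lipschitz with $|c|\le1$. Put
$$h=\lceil\sqrt L\rceil,\quad f(t,i)=\mathbf 1_{[0,h]}(t)\,(1-|i|/L)_+,\quad \Sigma=\sum_{z\in U}f(z),\quad G=\int f\,\nabla c\,dz .$$
Summation by parts gives $G=\int_0^h g(t)\,dt$. Here $g(t)$ is the average of $c$ over the wires in $(-L,0]$ at time $t$, minus its average over those in $(0,L]$. In particular $|G|\le2h$.

A move changes $G$ by at most $|\nabla c|$ times the integral, over its lens, of the absolute second spatial difference of $f$. That difference has total mass $4h/L$. So Lemma 10 gives
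$$\mathbb M[|\nabla c|\,|\Delta G|]\le Ch/L. \tag{8}$$

Apply Proposition 6(b) to the number of swaps at an edge in unit time, truncated at $L^{1/8}$, and control the truncation by 6(c). As the tent function is an average of indicators of intervals, we get $\mathbb E|\Sigma-\mathbb E\Sigma|\le ChL^{7/8}$. Put
$$H=hL^{15/16},\qquad \Theta=H\tanh\frac{\Sigma-\mathbb E\Sigma}{H},\qquad \Theta'=\operatorname{sech}^2\frac{\Sigma-\mathbb E\Sigma}{H}.$$
Then $\Delta\Theta=\vartheta\,(f(z)-f(z^*))$, where the divided difference $\vartheta\in[0,1]$ is invariant under the involution and satisfies $|\vartheta-\Theta'|\le1/H$.

Proposition 9 applies to $\Theta g(t)$ for each $t$, and hence to $\Theta G$. Let a bar denote the mean of the values at $U$ and $U^z$. Using $\Delta(\Theta G)=\bar\Theta\Delta G+\bar G\Delta\Theta$ and the involution,
$$0=\mathbb M[\nabla c\,\bar\Theta\,\Delta G]+2\,\mathbb M[\nabla c\,f(z)\,\vartheta\,\bar G].$$
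By (8), the first term is $O(Hh/L)$. Replacing $\vartheta\bar G$ by $\Theta'G$ in the second term costs $O(h/L+h^2L/H)$, and turns it into $2\mathbb E[\Theta'G^2]$. Hence
$$\mathbb E[\Theta'G^2]\le Ch^2L^{-1/16}.$$

Outside probability $CL^{-1/16}$ we have $\Theta'\ge\operatorname{sech}^21$. So $\mathbb E|G|/h\le CL^{-1/32}$. Only swaps at three edges change $g$, so $\mathbb E|g(t)-g(0)|\le Ct/L$. Thus $\mathbb E|g(0)|\le CL^{-1/32}$.

Sum this estimate over the scales $L,2L,4L,\dots$ and use the ergodic theorem. This gives
$$\mathbb E\Big|\frac1L\sum_{x=1}^Lc(S_x)-\int c\,d\mu\Big|\le CL^{-1/32}.$$
To finish, sandwich $\mathbf 1_A$ between Lipschitz functions, using that the distribution function of $\mu$ is $\frac12$-Hölder. ∎

**Proof of Theorem 2.** Let $m$ be a large integer. Divide $[-\pi,\pi]$ into consecutive *bands* $1,\dots,m$ of $\mu$-measure $1/m$. Each has length at most $\pi^2/m$. Let $v_j$ be the mean speed in band $j$. Let $\phi_j(t)$ be $m/t$ times the net upward flux of band $j$ through edge $0$ during $[0,t]$. Then $\mathbb E\phi_j(t)=v_j$, and $\|\phi_j(t)\|_2\le Cm$ by Proposition 6(c).

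*Displacements are trapped between fluxes.* For integer $t$, call a wire starting in $[1,t]$ *tame* if it makes at most $m^{10}t$ swaps during $[0,t]$. Let $\mathcal G_t$ be the event that:

- all but at most $t/(2m)$ of these wires are tame;
- at times $0$ and $t$, for every band and every $|x|\le2m^{10}t$, the number of wires of that band in $(0,x]$ is within $t/(10m^2)$ of $x/m$. For $x<0$ we use minus the count in $(x,0]$.

Proposition 6(c) controls the first condition. Proposition 11, applied to consecutive intervals of length $\lfloor\sqrt t\rfloor$, controls the second. So there is an integer $C_1$ with $\mathbb P(\mathcal G_t^c)\le Cm^{-19}$ for $t\ge m^{C_1}$.

On $\mathcal G_t$, consider a tame wire of band $j$ with displacement $Z$. The net upward flux of another band $i$ across it is within $t/(5m^2)$ of $(t\phi_i(t)-Z)/m$. This flux is nonpositive for $i<j$ and nonnegative for $i>j$. Hence
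$$\phi_i(t)-\frac1m\le\frac Zt\le\phi_{i'}(t)+\frac1m\qquad(i<j<i'). \tag{9}$$

*Fluxes are nearly local.* Put $L=m^{C_1}$ and fix $j\le m-3$. For each wire starting in $[1,L]$, record $Z(L)/L$ if it is tame and $0$ otherwise. Let $\Xi$ be the $((j+1)L/m)$-th smallest recorded value. Then $m^{-10}\Xi$ is a $2m^{10}L$-statistic.

On $\mathcal G_L$, fewer than $(j+1)L/m$ of these wires are non-tame or lie in bands at most $j$. At least $(j+1)L/m$ are tame and lie in bands at most $j+2$. So (9) gives
$$\phi_j(L)-1/m\le\Xi\le\phi_{j+3}(L)+1/m\quad\text{on }\mathcal G_L .$$
Consequently $\mathbb E(\phi_j(L)-\Xi-1/m)_+\le Cm^{-8}$ and $\mathbb E\,\Xi\le v_{j+3}+1/m+Cm^{-8}$.

*Averaging.* Let $R$ be a large fixed power of $L$, and put $t=LR^2$. Fluxes through neighbouring edges differ by at most one. So $\phi_j(t)$ is within $mR/t$ of the average of the translates of $\phi_j(L)$ by $(pL,x)$, for $0\le p<R^2$ and $1\le x\le R$. Apply Proposition 6(b) to $\Xi$ separately for each $p$. This gives
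$$\mathbb E\big(\phi_j(t)-v_{j+3}-2/m\big)_+\le Cm^{-8}.$$
Thus, outside probability $Cm^{-6}$, we have $\phi_j(t)\le v_{j+3}+3/m$ for all $j\le m-3$.

By (9), the wire starting at $1$ satisfies $Z(t)/t\le S+C/m$ outside probability $C/m$; this allows for the four highest bands. The variable $Z(t)/t-S$ has mean zero and bounded second moment. Therefore
$$\mathbb E|Z(t)-tS|\le Ctm^{-1/2}\qquad\text{for }t=m^{C_2},$$
with $C_2$ absolute. The left side is subadditive in $t$ and always at most $Ct$. For general large $t$, choose $m^{C_2}\asymp\sqrt t$ and use subadditivity. ∎

## 6. Proof of Theorem 1

We may assume that $\varepsilon$ is small and that $n$ exceeds any fixed power of $1/\varepsilon$. It suffices to bound $\mathbb P(\mathsf d_n>C\varepsilon)$. Call an event *likely* if its complement has probability at most $C\exp(-\varepsilon^Cn)$. After enlarging $C$, an intersection of $n^2$ likely events is likely. Put
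$$\eta=\varepsilon^{26},\qquad \delta=\varepsilon^4,\qquad e(s)=(\cos\pi s,\sin\pi s).$$

**Step 1: most wires are close to sine curves.** We use the energy-minimizing property of the Archimedean path [Br, RVV]. Fast wires are handled by counting swaps, as in [DV].

Divide $[0,T]$ into equal slabs of length $L\asymp\eta^{-C_3}$, with $C_3$ large. For a wire in a slab, let $Q$ be its number of swaps and $V$ its displacement divided by $L$. Call it *good* if $Q\le L^2$ and $|V|\le4$. Define its *waste* by
$$\omega=(Q/L)\,\mathbf 1\{Q>L^2\}+|V|\,\mathbf 1\{Q\le L^2,\ |V|>4\}.$$
Both $V^2\mathbf 1_{\rm good}$ and $Q/L-\omega$ are $2L^2$-statistics after division by $L$. In $U^\lambda$, Theorem 2 and Proposition 6(c) give, uniformly in $\lambda\le1$,
$$\mathbb E[V^2\mathbf 1_{\rm good}]\le\pi^2\lambda^2/2+\eta,\qquad \mathbb E[Q/L-\omega]\ge8\lambda/\pi-\eta .$$

The number of swaps of $X$ in a slab is binomial with mean $nL$. So it is likely that the average of $Q/L$ over the wires is at most $2+\eta$. By Proposition 6(d) and stationarity, it is likely that in every slab
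$$\frac1n\sum_aV^2\mathbf 1_{\rm good}\le\frac{\pi^2}3+C\eta,\qquad \frac1n\sum_a\omega\le C\eta .$$

Let $g_a$ be the continuous function on $[0,1]$ with slope $V\mathbf 1_{\rm good}$ on each rescaled slab, normalized by $g_a(1)=-g_a(0)$. Then $\|g_a-y_a\|_\infty$ is at most $CL^2/T$ plus twice the average waste of wire $a$. Hence $\frac1n\sum_a\|g_a-y_a\|_\infty\le C\eta$. Since $\frac1n\sum_ay_a(s)^2\ge\frac13$ for every $s$,
$$\frac1n\sum_a\int_0^1\big(g_a'^2-\pi^2g_a^2\big)\le C\eta .$$

The Fourier frequencies of $g_a$ are odd multiples of $\pi$. Let $\zeta_a\cdot e$ be its first harmonic. The $a$-th integral above is at least $\frac89\int((g_a-\zeta_a\cdot e)')^2\ge\frac89\|g_a-\zeta_a\cdot e\|_\infty^2$. So it is likely that
$$\frac1n\sum_a\|y_a-\zeta_a\cdot e\|_\infty\le C\sqrt\eta. \tag{10}$$

**Step 2: every sine curve is followed.** At each time the values $y_a(s)$ are equally spaced in $[-1,1]$. So (10) gives, for $\xi\in\mathbb R^2$,
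$$\Big|\frac1n\sum_a\exp(i\xi\cdot\zeta_a)-\frac{\sin|\xi|}{|\xi|}\Big|\le C|\xi|\sqrt\eta .$$
The second term is the characteristic function of the Archimedean law, whose density on the unit disc is $(2\pi\sqrt{1-|\zeta|^2})^{-1}$.

Apply Fourier inversion to a smooth bump of radius $\delta/2$ centred at any $\zeta$ with $|\zeta|\le1$. At least a fraction $\delta^2/C-C\sqrt\eta/\delta$ of the points $\zeta_a$ lie within $\delta/2$ of $\zeta$. By (10), at most a fraction $C\sqrt\eta/\delta$ of the wires have error exceeding $\delta/2$. Therefore
$$\text{for every }|\zeta|\le1\text{ some wire satisfies }\|y_a-\zeta\cdot e\|_\infty\le\delta. \tag{11}$$

**Step 3: no wire lingers at the edge.** We show it is likely that
$$\text{there are no }a,s\text{ with }y_a(s)\ge1-\varepsilon^3\text{ and }y_a(s+\varepsilon)\ge1-\varepsilon^3. \tag{12}$$

Put $m=\lfloor\varepsilon^2n/48^2\rfloor$ and $x=n-1-m$. Let $k$ be supported on the last $m$ rows, let $j>x$, and put $w=l_j-2x\in[1,2m]$. By (1), $r_j(k)$ is the corresponding rate for a staircase with $m$ rows, multiplied by
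$$\frac{l_j}w\prod_{d=1}^x\Big(1-\frac1{2d+w}\Big)\ge\frac{l_j}{w}\sqrt{\frac w{2x+w}}\ge\frac12\sqrt{\frac nm}\ge\frac{24}\varepsilon .$$
By (2), the last $m$ rows of $k(\varepsilon T/4)$ therefore dominate the chain of the smaller staircase, with labels in $[0,1]$, at time $1-p$. Here $p=(1-\varepsilon/4)^{24/\varepsilon}\le e^{-6}$.

In the smaller staircase, drop the inequalities between the longest row and the others. The probability that $j=\lceil m/2\rceil$ labels in this row exceed $1-p$ is then bounded by
$$\frac{p^j\,(2m-1)!!}{j!\,(m-j)!}\le4^mp^j\le e^{-m}.$$
The same holds for the longest column, by symmetry.

It is also likely that at most $\varepsilon N/2$ swaps occur by time $\varepsilon T/4$. So by (B) it is likely that, for every $r\ge\varepsilon N/2$, no wire has net displacement above $n-1-m/2$ during the last $N-r$ swaps. Apply this to all $2N$ cyclic shifts of the extended swap sequence. It is likely, too, that every time interval of length $\varepsilon T$ contains at least $\varepsilon N/2$ swaps.

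A wire violating (12) has $y_a(s+1)\le-1+\varepsilon^3$. It therefore moves at least $(n-1)(1-\varepsilon^3)>n-1-m/2$ positions during $[(s+\varepsilon)T,(s+1)T]$. This contradiction proves (12).

**Step 4: all wires.** This step is a quantitative form of the idea in [D, §8]. Assume (11) and (12). Both are preserved by time shifts and reflections. Fix a wire $y$, and shift time so that $|y(0)|\le\delta$. Any other wire crosses it exactly once in $(0,1]$.

First we claim that
$$|y(s)|\le\sin\pi s+8\varepsilon\qquad(0\le s\le1). \tag{13}$$
If not, by symmetry we may assume $y(s_0)>\sin\pi s_0+8\varepsilon$ with $s_0\le\frac12$. Since $y\le1$, this forces $s_0<\frac12-2\varepsilon$. For $\phi\in\{\varepsilon,2\varepsilon\}$, take a wire within $\delta$ of $\sin\pi(s+\phi)$. It is above $y$ at time $0$ and below $y$ at time $s_0$, so it is still below $y$ at time $\frac12-\phi$. Thus $y(\frac12-\phi)\ge1-\delta$ for both values of $\phi$, contradicting (12).

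For $s\in[\varepsilon,1-\varepsilon]$, let $v(s)$ be the point of $[-1,1]$ nearest to $y(s)/\sin\pi s$. Suppose that $v(s_2)-v(s_1)>\varepsilon$, and let $v$ be the midpoint of these two values. Then $|v|\le1-\varepsilon/2$, and
$$y(s_1)<v\sin\pi s_1-\varepsilon^2,\qquad y(s_2)>v\sin\pi s_2+\varepsilon^2 .$$
Take a wire within $\delta$ of $v\sin\pi s\mp3\delta\cos\pi s$, with the minus sign if $s_1<s_2$ and the plus sign otherwise. Its order relative to $y$ alternates along the three times $0,\min(s_1,s_2),\max(s_1,s_2)$, which is impossible.

So $v(\cdot)$ oscillates by at most $\varepsilon$. With (13), this gives $|y(s)-v(\frac12)\sin\pi s|\le C\varepsilon$ on $[0,1]$. Every wire is therefore within $C\varepsilon$ of a sine curve.

**Step 5: the great circle.** By the Dvoretzky–Kiefer–Wolfowitz inequality, it is likely that the $r$-th swap time is within $\varepsilon T$ of $rT/N$ for all $r$. So the conclusion of Step 4 also holds in the discrete time of Section 1, to which we now return. It gives
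$$\sup_s\|y(s)-y(0)\cos\pi s-y(\tfrac12)\sin\pi s\|_\infty\le C\varepsilon .$$
All the vectors $y(s)$ have the same squared Euclidean norm, which is of order $n$. Taking $s=\frac14$ gives $|\langle y(0),y(\frac12)\rangle|\le C\varepsilon n$. Orthogonalizing $y(\frac12)$ against $y(0)$ and restoring its length changes each coordinate by at most $C\varepsilon$. Thus $\mathsf d_n\le C\varepsilon$ is likely, which proves the upper bound.

**The lower bound.** Put $s=3\sqrt\varepsilon\le\frac12$. Replace each label $\ell$ in row $n-1$ by $sT+(1-s)\ell$. This map is injective, preserves the tableau inequalities, and has Jacobian $(1-s)^{n-1}$. So with probability at least $(1-s)^{n-1}$, wire $n$ does not move before time $sT$. At least $sN/2$ swaps occur by then, except with probability $e^{-sN/8}$.

When both events occur, $y_n=1$ on $[0,s/2]$. Every function $f=\zeta\cdot e$ satisfies $f(0)+f(s/2)=2\cos(\pi s/4)f(s/4)$. Hence
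$$4\mathsf d_n\ge2\big(1-\cos(\pi s/4)\big)\ge s^2/2>4\varepsilon .$$
For large $n$, $(1-s)^{n-1}-e^{-sN/8}\ge e^{-2sn}$. This completes the proof. ∎
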